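# Quasi-isometric Rigidity of Random Groups: from one relator to stretched-exponentially many

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study quasi-isometries of random groups with $m\geq 2$ generators and $n$ relators of length $l\to\infty$, where $1\leq n\leq \exp(l^{1/1000})$. With overwhelming probability, every self quasi-isometry of such a group is at bounded distance from a translation. Two such groups are quasi-isometric only if their presentations agree up to the obvious symmetries. In particular, generic one-relator and few-relator groups are quasi-isometrically rigid.

## 1 Introduction

A basic problem about random groups, going back to Gromov [Gro93, Sec. 9.B] (see also [Oll05, Sec. IV.b]), is to tell them apart up to quasi-isometry. These groups are hyperbolic, and their boundaries are typically Menger curves [Cha95, DGP11], so the topology of the boundary does not help.

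Work on this problem has centred on conformal dimension. In the density model it grows linearly with the relator length, by results of Mackay [Mac12, Mac16], Oppenheim [Opp21] and, at all densities $0<d<1/2$, Frost [Fro22]. Hence infinitely many quasi-isometry classes occur as $l\to\infty$. These estimates do not distinguish two groups sampled with the same parameters. With a fixed number of relators the conformal dimension tends to $2$ [Mac16], and that paper leaves open whether infinitely many classes occur in this case.

Much more has been expected. Kapovich and Benakli [KB02] suggested that generic small cancellation groups should be quasi-isometrically rigid. The corresponding statement for isomorphisms was proved by Kapovich, Schupp and Shpilrain for one relator [KSS06], and recently by Kapovich for any fixed number of relators [Kap26]. We prove it for quasi-isometries.

Write $G\sim\mathcal G_{m,l,n}$ if $G=\langle S\mid R\rangle$, where $|S|=m$ and $R$ consists of $n$ independent, uniformly chosen, cyclically reduced words of length $l$. An event holds *with overwhelming probability* if its probability tends to $1$ as $l\to\infty$.

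**Theorem 1.1** (Quasi-isometric rigidity). Let $m\geq2$ and $1\leq n=n(l)\leq\exp(l^{1/1000})$. With overwhelming probability, every self quasi-isometry of $G\sim\mathcal G_{m,l,n}$ is at bounded distance from a unique left translation. That is, the natural map $G\to\mathrm{QI}(G)$ is an isomorphism.

A *relabelling* is an automorphism of the free group on $S$ that permutes $S\cup S^{-1}$. Two presentations are *equivalent* if they differ by a relabelling and by reordering, inverting and cyclically permuting relators.

**Theorem 1.2** (Quasi-isometric classification). For $m,n$ as above there is a set of presentations, of overwhelming probability in $\mathcal G_{m,l,n}$, two members of which define quasi-isometric groups if and only if they are equivalent. With overwhelming probability, two independent samples of $\mathcal G_{m,l,n}$ are not quasi-isometric.

**Corollary 1.3** (Algebraic consequences). For $m,n$ as above, $G\sim\mathcal G_{m,l,n}$ has the following properties with overwhelming probability.

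1. Every finitely generated group quasi-isometric to $G$ has a homomorphism to $G$ with finite kernel and image of finite index.
2. Every isomorphism between finite index subgroups of $G$ is conjugation by an element of $G$.

**Corollary 1.4** (Counting quasi-isometry classes). Fix $m\geq 2$ and $n\geq1$. The number of quasi-isometry classes of groups with $m$ generators and $n$ cyclically reduced relators of length $l$ is
$$(1+o(1))\,\frac{(2m-1)^{nl}}{2^{m+n}\,m!\,n!\,l^{n}}.$$

A positive proportion of two-generator one-relator groups are (finitely generated free)-by-cyclic [DT06]. So we also obtain infinitely many pairwise non-quasi-isometric hyperbolic free-by-cyclic groups, each equal to its own quasi-isometry group.

These results follow from a deterministic theorem about *typical* presentations. These are defined by explicit conditions on subword counts (Definition 2.1).

**Theorem 1.5** (Rigidity of typical presentations). For each $m\geq2$ there is $N_0$ with the following property. Let $G=\langle S\mid R\rangle$ and $G'=\langle S\mid R'\rangle$ be typical presentations on $m$ generators with the same total relator length $N\geq N_0$, and let $f:G'\to G$ be a quasi-isometry. Then there are $g\in G$ and a relabelling $\theta$, realising an equivalence from $R'$ to $R$, such that $f$ is at bounded distance from $x\mapsto g\theta(x)$. The bound depends only on the presentations and the constants of $f$. If $R=R'$, then $\theta$ is the identity and $g$ is unique.

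**Remark 1.6.** Relators of a typical presentation need not have equal lengths, and Theorem 1.1 also holds when they are sampled among words of length at most $l$. In the language of the density model, our range corresponds to densities up to order $l^{-0.999}$. We do not treat a fixed density $d>0$. The loss in Lemma 4.5 forces us to take relators longer than a fixed power of the piece length.

Among hyperbolic spaces, rigidity of quasi-isometries is known for quaternionic and octonionic hyperbolic spaces [Pan89], for Fuchsian buildings [BP00, Xie06], and for examples with topologically rigid boundary [KK00]. Fuchsian buildings are closest to our setting. The proofs for them use a Loewner metric on the boundary, and no such metric is known for random groups.

We argue differently. Each $2$-cell of the Cayley complex carries a circle-valued function, with gradient in $\ell^p$, that winds around that cell and no other. After pulling back by a quasi-isometry the gradient is still in $\ell^p$, but its norm depends on the quasi-isometry constants. The number of components at infinity of the thickened level sets does not depend on them. Our main estimate, Theorem 4.7, shows that these numbers control the norm once the function has been averaged. The averaged function then varies so slowly that it winds around exactly one cell. This gives a bijection of cells, from which we recover the edges and their labels.

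Several ingredients have earlier sources. The $\ell^p$ framework is that of [BP03]. The functions in Section 4.2 are modelled on the cocycles of Bourdon and Kleiner [BK15] and the branching walls of Mackay [Mac16]. Pushing paths outwards across cells is familiar from [Cha95, DGP11] and from round trees. Counting components of level sets is in the spirit of total persistence [CEHM10]. Recognising edges as minimal cuts follows ideas of Cashen and Macura [CM11] and the Whitehead graph estimate of [KSS06].

### Organisation

In Section 2 we define typical presentations, show that they are generic, and recall some small cancellation theory. In Section 3 we describe the Cayley complex as seen from a base vertex. In Section 4 we introduce the count of level sets and prove the main estimate. In Section 5 we recover cells, edges and labels, and deduce the results above.

## 2 Preliminaries

Fix $m\geq2$ and put $b=2m-1$. Constants in $O(\cdot)$ depend only on $m$.

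### 2.1 Random Groups

Let $R=(r_1,\dots,r_n)$ be a list of cyclically reduced words. Set
$$N=\sum_i|r_i|,\qquad l=\min_i|r_i|,\qquad \tau=N/m,\qquad k=\lceil 3\log_bN\rceil .$$
Let $R^*$ be the list of the $2N$ cyclic permutations of the words $r_i^{\pm1}$. For a reduced word $w$, let $\#w$ be the number of members of $R^*$ beginning with $w$. Note that $\#w=\#w^{-1}$.

**Definition 2.1** (Typical presentation). The presentation $\langle S\mid R\rangle$ is *typical* if the following hold.

- **(T1)** $l\geq k^{900}$.
- **(T2)** $\#w\leq1$ for every reduced word $w$ of length $k$.
- **(T3)** $0.99\,\tau b^{1-|w|}\leq\#w\leq1.01\,\tau b^{1-|w|}$ for every reduced word $w$ with $1\leq|w|\leq k/10$.
- **(T4)** For distinct $a,c\in S$ we have $\#a\neq\#c$ and $\#(aac)\neq\#(a^{-1}a^{-1}c^{\pm1})$.

**Proposition 2.2** (Genericity). Prescribe relator lengths with $\log N\leq 2l^{1/1000}$, and choose the relators independently and uniformly. The presentation is typical with probability tending to $1$ as $l\to\infty$, uniformly in the prescribed lengths.

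*Proof.* Condition (T1) holds for large $l$.

Let $A$ be the $0$–$1$ matrix indexed by $S\cup S^{-1}$ with $A(x,y)=0$ exactly when $y=x^{-1}$. It is symmetric, with eigenvalue $b$ on the constant vectors and all other eigenvalues $\pm1$. Thus
$$A^j(x,y)=\frac{b^j}{2m}\bigl(1+O(b^{-j})\bigr),$$
and there are $\operatorname{tr}A^L=b^L+O(1)$ cyclically reduced words of length $L$.

For (T2), consider two members of $R^*$. Occurrences of $w$ and $w^{-1}$ in a relator cannot overlap, since the overlap would be its own inverse. In all other cases we can reveal letters in order so that agreement of the two prefixes forces $k$ letters. This has probability $O(b^{-k})$. So (T2) fails with probability $O(N^2b^{-k})=O(1/N)$.

For (T3), let $|w|=j\leq k/10$ and $q=b^{1-j}/2m$. In a relator of length $L$, the word $w$ occurs at a given position with probability $q(1+O(b^{j-L}))$. Two non-overlapping occurrences of $w^{\pm1}$, separated by gaps $i$ and $i'$, have covariance $O(q^2(b^{-i}+b^{-i'}))$. Each position overlaps $O(k)$ others. Hence $\#w$ has mean $(1+o(1))2Nq$ and variance $O(kNq)$. By Chebyshev's inequality, summed over $w$, condition (T3) fails with probability $O(kb^{k/5}/N)=o(1)$.

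For (T4), cut $r_1$ into blocks of length $8$. Replacing a block $c^8$ by $c^3aac^3$ increases $\#a-\#c$ by $4$ and $\#(aac)-\#(a^{-1}a^{-1}c)$ by $1$. Replacing it by $ccac^{-1}aacc$ increases $\#(aac)-\#(a^{-1}a^{-1}c^{-1})$ by $1$.

Fix one of these three differences and its replacement word $V$. By the covariance estimate, the number of blocks equal to $c^8$ or $V$ tends to infinity in probability. Given the positions of these blocks and all other letters, the blocks are independent fair choices. So the difference vanishes with probability $o(1)$. ∎

From now on presentations are typical and $N$, hence $k$, is large in terms of $m$.

### 2.2 Diagrams and Cochains

Let $X$ be the Cayley $2$-complex. Distances are measured in its $1$-skeleton, regarded as a metric graph. By (T1) and (T2) the presentation is $C'(1/6)$ and has no proper powers or repeated relators. We use the following standard facts [LS77, Str90, MW02, Wis04].

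- The group is torsion-free and hyperbolic, and $X$ is contractible.
- The boundary of each $2$-cell is an embedded cycle. We call it a *cell*, and write $l_D$ for the length of a cell $D$.
- Two distinct cells that meet do so in a path. By (T2) this path has fewer than $k$ edges.
- Every embedded cycle has length greater than $l/2$. So a reduced path of length at most $l/4$ is the unique geodesic between its ends.
- If two geodesics meet exactly in their endpoints, a reduced diagram between them is a single $2$-cell or a ladder whose end cells contain the two endpoints. (Subdivide edges if an endpoint is a midpoint.)

A reduced path with label $w$, where $1\le |w|\leq l$, lies in exactly $\#w$ cells. Each vertex lies in $N$ cells.

**Lemma 2.3** (Diverging geodesics). If two geodesics from a point $x$ to a vertex $o$ leave $x$ in different directions, then some cell $D$ contains the initial segment of length $l_D/2-k$ of each.

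*Proof.* Stop the geodesics where they first meet again, and let $D$ be the cell at $x$ in a reduced diagram. The two geodesics cover all but fewer than $k$ edges of $D$, and each covers length at most $l_D/2$. ∎

We identify finitely supported mod $2$ cochains with finite sets. Thus, for a finite set of edges $\alpha$, the set $\delta\alpha$ consists of the cells containing an odd number of edges of $\alpha$. The group $H^2_c(X)=H^2_c(X;\mathbb Z/2)$ consists of finite sets of cells modulo the sets $\delta\alpha$. We write $[C]$ for the class of a cell $C$.

Our complexes are contractible and cocompact. So a quasi-isometry between their vertex sets extends to a cellular proper homotopy equivalence, and induces an isomorphism on $H^2_c$ [Ger93]. The images of cells have size bounded in terms of the presentations and the quasi-isometry constants. Quasi-isometries at bounded distance induce the same isomorphism.

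## 3 Geometry of the Cayley Complex

In this section we fix a base vertex $o$ and write $|x|=d(o,x)$. We show that the cells form a forest, and that any edge can be bypassed in many ways further from $o$.

Each direction at a point is *inward* or *outward*, according as $|\cdot|$ decreases or increases. A *peak* is a point with at least two inward directions. It is a vertex or the midpoint of an edge.

A vertex $y$ is a *descendant* of a vertex $x$, and $x$ is an *ancestor* of $y$, if an outward path (possibly trivial) leads from $x$ to $y$. A descendant at distance one is a *successor*. We write $\mathrm{Cone}(Y)$ for the set of descendants of vertices of $Y$.

### 3.1 Heights on Cells

**Lemma 3.1** (Shape of cells). On each cell $D$, the function $|\cdot|$ has a unique maximum point $t_D$. Define
$$|D|=|t_D|-l_D/2,\qquad \mathrm{ht}_D(x)=l_D/2-d_D(x,t_D),$$
where $d_D$ is distance along $D$. Call $\mathrm{ht}_D(x)$ the *height* of $x$ on $D$. Then the following hold.

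1. The peaks are exactly the points $t_D$.
2. If $\mathrm{ht}_D(x)\geq k$, then $|x|=|D|+\mathrm{ht}_D(x)$, and every geodesic from $x$ to $o$ follows $D$ down to height $k$. If $\mathrm{ht}_D(x)\leq2k$, then $|D|\leq|x|\leq|D|+2k$.
3. No point has height at least $2k$ on two different cells.
4. Let $x$ be a vertex with $\mathrm{ht}_D(x)\geq2k$. A reduced path of length at most $l/4$ that leaves $x$ by an edge not in $D$ is outward, and meets no peak after $x$.
5. Cells are convex.
6. A vertex has at most two ancestors at any given distance up to $l/4$.

*Proof.* Let $x$ be a peak. Choose two geodesics to $o$ leaving $x$ in different directions, and let $D(x)$ be the cell given by Lemma 2.3. Any third geodesic diverges at $x$ from one of these two. The resulting cell shares more than $k$ edges with $D(x)$, so equals it. Hence every geodesic from $x$ to $o$ follows $D(x)$ for length $l_{D(x)}/2-k$.

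In particular, these two arcs of $D(x)$ contain no peaks in their interiors. The remaining arc has length $2k$, so $x$ is the unique maximum point on $D(x)$.

Now let $D$ be any cell and let $x$ be a maximum point on $D$. Then $x$ is a peak. Suppose $D\neq D(x)$. Starting from $x$, the cell $D$ follows $D(x)$ and leaves it within distance $k$, at a vertex $y$ which is not a peak. So it leaves outwards. It reaches a local maximum $x'$ within a further distance $k$, since $|x'|\leq|x|$. A geodesic from $x'$ through $y$ to $o$ shows that $D(x')$ and $D(x)$ share more than $k$ edges. They are therefore equal. This is impossible, as $D(x')$ contains the edge by which $D$ leaves $D(x)$.

Thus $D=D(x)$, which proves the first assertion, (1) and (2). If (3) failed, then by (2) two cells would share a path of length $k$.

In (4), the path starts outwards by (2) and remains outward until it meets a peak $t_E$. In that event $E$ contains the path from $x$ to $t_E$, and $\mathrm{ht}_E(x)\geq2k$. Then $E=D$ by (3), a contradiction.

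For (5), take $o$ on $D$. It has height at most $k$. A geodesic from a point of $D$ to $o$ stays in $D$ until it has height at most $k$. The remaining arc of $D$ to $o$ has length at most $2k$, so it is the unique geodesic.

Finally, inward paths branch only at peaks, and after a peak they meet no other within distance $l/4$. This gives (6). ∎

The two arcs of $D$ from height $k$ to $t_D$ are its *sides*.

**Definition 3.2** (High, low, children). A vertex is *high on $D$* if it has height at least $10k$ on $D$. It is *low* if it is high on no cell. A *low walk* is an outward path all of whose vertices, except possibly the first, are low.

A cell $E\neq D$ is a *child* of $D$, and $D$ is a *parent* of $E$, if $E$ contains a vertex that is high on $D$. Put $\mathcal C_0(D)=\{D\}$, and let $\mathcal C_{j+1}(D)$ be the set of children of cells in $\mathcal C_j(D)$.

Low vertices are not peaks. Hence **a low walk is determined by its length and its last vertex**.

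**Lemma 3.3** (Low successors). Every vertex has at least $b-1\geq2$ low successors.

*Proof.* If a successor $y$ of $x$ is high on $E$, then the edge $xy$ lies in $E$ and $\mathrm{ht}_E(x)\geq2k$.

Suppose $x$ has height at least $2k$ on some cell $D$. By Lemma 3.1(3) and (4), the $b-1$ edges at $x$ outside $D$ lead to low successors. If there is no such $D$, then neither $x$ nor an adjacent midpoint is a peak. So $x$ has at least $b$ successors, and all are low. ∎

**Lemma 3.4** (The forest of cells). Let $E$ be a child of $D$.

1. The path $E\cap D$ has height less than $2k$ on $E$, and $|E|>|D|$.
2. Every geodesic from a point of $E$ to $o$ follows $E$ until it meets $D$.
3. The cell $D$ is the only parent of $E$.

*Proof.* The path $E\cap D$ has height at least $9k$ on $D$. So (1) follows from Lemma 3.1(2) and (3).

By Lemma 3.1(4), the two arcs of $E$ leaving $E\cap D$ run outwards without peaks for distance $l/4$. They are then on the sides of $E$, and continue outwards to $t_E$ without meeting another peak. This proves (2).

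Suppose $x\in E$ is high on a cell $D'\neq E$. Then $|x|\leq|E|+2k$. By (2), a geodesic from $x$ to $o$ reaches $E\cap D$ within $2k$ steps. The vertex reached has height at least $8k$ on both $D$ and $D'$, so $D=D'$. ∎

### 3.2 Bridges

Let $D^+$ be the arc of $D$ through $t_D$ spanned by the vertices of height at least $15k$. Denote its endpoints by $x_D^1$ and $x_D^2$. The arcs $D^+$ are pairwise disjoint, and $D\setminus D^+$ has at most $32k$ edges.

**Lemma 3.5** (Bridges). Let $1\leq s\leq k/30$, and let $xx'$ be an edge. Let $y,y'$ be the ends of low walks of length $s$ from $x,x'$, and let $P$ be the reduction of the path $y\to x\to x'\to y'$. There are at least $\frac12\tau b^{-2s-2}$ cells $D\supset P$ in which the arc complementary to $P$ consists of outward paths from $y$ and $y'$ to $t_D$.

We call such a complementary arc a *bridge*. It contains $D^+$, because $y$ is low and $P$ is shorter than $k$.

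*Proof.* We have $y\neq y'$, since the walks have different starting points. Prolong $P$ at each end by an edge to a successor, keeping it reduced. This is possible because each vertex has at least two successors. By (T3), the prolonged path lies in at least $\frac12\tau b^{-2s-2}$ cells.

In any such cell $D$, the complementary arc leaves $y$ outwards and arrives at $y'$ inwards. Its first local maximum is a peak $t_E$. Since $y$ is low, Lemma 3.1(2) shows that this peak is more than $l/2-10k$ from $y$. Thus $D$ and $E$ share more than $k$ edges, and $E=D$. The same argument applies from $y'$. ∎

**Lemma 3.6** (Pushing paths outwards). Let $\gamma$ be a path from $z$ to $z'$.

1. If a low successor $\sigma x$ is chosen for each vertex $x$ of $\gamma$, then $\sigma z$ and $\sigma z'$ are joined by a path in $\mathrm{Cone}(\sigma\gamma)$.
2. The vertices $z,z'$ are joined by a path in $\mathrm{Cone}(\gamma)$ on which $|\cdot|\geq\min(|z|,|z'|)$.

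*Proof.* For (1), concatenate bridges with $s=1$. Adding the edges from $z$ to $\sigma z$ and from $\sigma z'$ to $z'$ gives a path in $\mathrm{Cone}(\gamma)$ whose interior vertices satisfy $|\cdot|>\min_\gamma|\cdot|$. Iterating proves (2). ∎

We also choose bridges at random. Fix $s$ as in Lemma 3.5. From each vertex $x$, independently, take $s$ steps, each to a uniformly chosen low successor. Call the endpoint $y_x$. For each edge $e=xx'$, choose $D_e$ uniformly among the cells given by Lemma 3.5 for $y_x,y_{x'}$. Let $\gamma_e\subset D_e$ be the bridge.

**Lemma 3.7** (Random bridges spread out). For every cell $D$ and every edge $e'$,
$$\sum_e\mathbb P(D_e=D)=O(kb^{2s}/\tau),\qquad \sum_e\mathbb P(e'\in\gamma_e\setminus D_e^+)=O\bigl(k(b-1)^{-s}\bigr).$$

*Proof.* If $D_e=D$ and $x$ is an endpoint of $e$, then $y_x$ is one of the $O(k)$ low vertices of $D$. Since $y_x$ determines $x$, only $O(k)$ edges contribute to the first sum. Each contributes at most $2b^{2s+2}/\tau$.

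If $e'\in\gamma_e\setminus D_e^+$, then for some endpoint $x$ of $e$, the vertex $y_x$ is an ancestor of an endpoint of $e'$ at distance at most $15k$. There are $O(k)$ such ancestors by Lemma 3.1(6). Each determines $x$, and is reached from $x$ with probability at most $(b-1)^{-s}$. ∎

## 4 Level Sets at Infinity

In this section we bound the gradient of certain functions independently of any quasi-isometry constants. For a complex function $v$ on the vertices and an edge $e=xx'$, write $|dv(e)|=|v(x)-v(x')|$. Set
$$p=\frac{k\log b}{400\log k},\qquad \epsilon=k^{-801}.$$
Thus $b^{k/p}=k^{400}$, $\ 2\leq p\leq k$, and $k^{1/p}=O(1)$.

### 4.1 A Quasi-isometry Invariant

**Definition 4.1** (Linked sequences). A sequence of vertices *escapes* if it eventually leaves every finite set. Let $h>0$. Two escaping sequences $(z_i),(z_i')$ are *$h$-linked* for a function $u$ if, for every finite set $F$, there are an index $i$ and a path $\gamma$ from $z_i$ to $z_i'$ avoiding $F$ with $\operatorname{diam}u(\gamma)\leq h$.

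Let $\Lambda(u,h)$ be the supremum of the sizes of families of escaping sequences no two of which are $h$-linked.

**Lemma 4.2** (Invariance). Let $f:X'\to X$ be a quasi-isometry, and let $u,v$ be functions on $X,X'$ respectively. Suppose that $du$ and $v-u\circ f$ tend to zero at infinity. If $(fz_i)$ and $(fz_i')$ are $h$-linked for $u$, then $(z_i)$ and $(z_i')$ are $2h$-linked for $v$. In particular, $\Lambda(v,2h)\leq\Lambda(u,h)$.

*Proof.* Let $\bar f$ be a quasi-inverse. Given a path $\gamma$ from $fz_i$ to $fz_i'$, join consecutive points of $z_i,\bar f(\gamma),z_i'$ by geodesics. For each vertex $w$ of the new path, $f(w)$ is within bounded distance of $\gamma$. If $\gamma$ avoids a large enough finite set, then the new path avoids any prescribed finite set, and each $v(w)$ is within $h/2$ of $u(\gamma)$. ∎

### 4.2 Winding Around One Cell

Orient the cells arbitrarily. If a real $1$-cochain $\omega$ has integer coboundary, then its integrals over closed paths are integers. So $u(x)=\exp\bigl(2\pi\mathrm i\int_o^x\omega\bigr)$ is well defined.

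**Proposition 4.3** (Test functions). For every cell $C$ there is a real $1$-cochain $\omega\in\ell^p$ with $\delta\omega=1_C$, whose associated function $u$ has the following properties.

1. Two escaping sequences with $|u(z_i)-u(z_i')|\leq h$ for infinitely many $i$ are $(h+50\epsilon)$-linked.
2. $\Lambda(u,60\epsilon)\leq1/\epsilon$, and $\Lambda(u,60\epsilon^j)\leq b^{kj}$ for all $j\geq1$.

*Proof.* Take $o\in C$. By Lemma 3.4 the generations $\mathcal C_j=\mathcal C_j(C)$ are disjoint. Also $|\mathcal C_j|\leq N^{2j}$.

In each cell $D$ choose a path $I_D$ of $k/\epsilon$ edges, with all its vertices high on $D$. Let $\iota_D$ be the cochain with value $\epsilon/k$ on these edges, oriented along $D$, and zero elsewhere. Then $\delta\iota_D$ equals $1$ on $D$, has absolute value at most $\epsilon$ on children of $D$, and vanishes on other cells.

Put $\lambda_C=1$, and inductively put $\lambda_E=-\lambda_D\,\delta\iota_D(E)$ when $E$ is a child of $D$. Define
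$$\omega=\sum_{j\geq0}\ \sum_{D\in\mathcal C_j}\lambda_D\iota_D .$$
The summands have disjoint supports, and $\delta\omega=1_C$ because parents are unique. We have $|\lambda_D|\leq\epsilon^j$ on $\mathcal C_j$. Hence $\|\omega\|_p^p\leq\sum_j(b^k\epsilon^p)^j<\infty$.

For $j\geq1$, let $Y_j$ be the union of the cells of generation less than $j$. By Lemmas 3.4(2) and 3.1(5), every geodesic to $o$ from a point of $D\in\mathcal C_i$ stays in the chain of successive parents from $D$ to $C$. So $Y_j$ contains all ancestors of its vertices.

A cell of this chain can meet $I_E$ only if it is $E$ or a child of $E$. It follows that an outward path meets at most one of the arcs $I_E$ from each generation. Therefore
$$u\text{ varies by at most }2\pi\sum_{i\geq j}\epsilon^i\leq7\epsilon^j\text{ along an outward path with no edge in }Y_j. \tag{4.1}$$

The vertices outside $Y_j$ are covered by the cones of the vertices $y\notin Y_j$ adjacent to $Y_j$. There are at most $4mN^{2j-1}\leq b^{kj}$ such cones, and $u$ has diameter at most $14\epsilon^j$ on each. By Lemma 3.6(2), two escaping sequences that lie in the same cone for infinitely many indices are $14\epsilon^j$-linked. The pigeonhole principle gives the second bound in (2).

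For (1), take $z,z'\notin C$. Follow geodesics towards $o$ until they first meet $C$, at $x$ and $x'$. On $C$ we have $\omega=\iota_C$, so $u$ runs monotonically once around the circle. One of the arcs of $C$ from $x$ to $x'$ therefore has image of diameter $|u(x)-u(x')|$. By (4.1), we obtain a path $\gamma$ from $z$ to $z'$ with
$$\operatorname{diam}u(\gamma)\leq|u(z)-u(z')|+28\epsilon .$$

Every vertex has a low successor outside $C$. Indeed, a vertex other than $o$ has at most one successor in $C$, and all neighbours of $o$ are low. Use these successors in Lemma 3.6(1), and then apply Lemma 3.6(2). This joins $z$ to $z'$ inside $\mathrm{Cone}(\{z,z'\}\cup\sigma\gamma)$ by a path on which $|\cdot|\geq\min(|z|,|z'|)$. By (4.1), the values of $u$ on this cone are within $7\epsilon$ of $u(\gamma)$. This proves (1).

Among more than $1/\epsilon$ points of the unit circle, two are within $10\epsilon$ of each other. So (1) gives the first bound in (2). ∎

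### 4.3 Cells Trap Level Sets

We now bound $\Lambda$ from below. In this subsection the base vertex is arbitrary, and $v$ is any function with $\|dv\|_p<\infty$. We will use the inequality $\sum_{j\geq0}2^{-j/p}\leq3p$. An infinite low walk is called a *low ray*.

**Lemma 4.4** (Rays of small variation). There are numbers $W(x)\geq0$ with $\|W\|_p\leq3p\|dv\|_p$ such that, from each vertex $x$, some low ray has total $v$-variation at most $W(x)$.

*Proof.* Let $e_1(x),e_2(x),\dots$ be the edges of the random low ray from $x$, and put $W(x)=\sum_j\mathbb E|dv(e_j(x))|$. A given edge can be $e_j(x)$ for at most one $x$, and then with probability at most $2^{-j}$. Hence
$$\sum_x\mathbb E|dv(e_j(x))|^p\leq2^{-j}\|dv\|_p^p .$$
Now apply the inequalities of Jensen and Minkowski. ∎

The next lemma says that a path cannot leave the region above $D^+$ without coming close to the value of $v$ at one end of $D^+$.

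**Lemma 4.5** (Trapping). There are numbers $M(D)\geq\max_{e\subset D^+}|dv(e)|$, with $\|M\|_p=O(k^2)\|dv\|_p$, having the following property. Let $D\neq D^*$ be cells with $|D^*|\leq|D|$. Let $z$ and $z^*$ be vertices on low rays starting in $D^+$ and $(D^*)^+$ respectively. Then every path $\gamma$ from $z$ to $z^*$ contains a vertex $y$ with
$$\min_{\nu=1,2}|v(y)-v(x_D^\nu)|\leq M(D).$$

*Proof.* Let $\mu(D)$ be the maximum of $|dv|$ over edges having an endpoint which is a descendant, at distance at most $20k$, of a vertex high on $D$. By Lemma 3.1(3) and (6), each edge is considered for $O(k)$ cells. So $\|\mu\|_p=O(1)\|dv\|_p$. Put
$$M(D)=36k\sum_{j\geq0}\Bigl(2^{-j}\sum_{E\in\mathcal C_j(D)}\mu(E)^p\Bigr)^{1/p}.$$
For fixed $j$, a cell $E$ belongs to $\mathcal C_j(D)$ for at most one $D$. Hence $\|M\|_p\leq108kp\|\mu\|_p=O(k^2)\|dv\|_p$.

On each side of each cell, *mark* one edge with heights in $[12k,12k+2]$ and one with heights in $[14k,14k+2]$. Suppose $E'\neq E$ contains a marked edge of $E$. Then $E'$ is a child of $E$, it contains no other marked edge of $E$, and all vertices of $E'\cap E$ are high on $E$. By Lemma 3.4(2),
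$$|dv|\leq\mu(E)\quad\text{on }E'\setminus (E')^+ . \tag{4.2}$$
This arc has at most $32k$ edges. It contains $E'\cap E$ and the marked edges of $E'$.

Let $\rho$ and $\rho^*$ be geodesics from $o$ to $z$ and $z^*$ that end along the given rays. Each vertex of $\rho$ is low, or has height at least $2k$ on $D$, or satisfies $|\cdot|<|D|+2k$. So $\rho$ contains no vertex high on a cell $E\neq D$ with $|E|\geq|D|$. The corresponding statement holds for $\rho^*$ and $D^*$. Consequently:

- $\rho$ contains the marked edges on one side of $D$, and neither marked edge on the other side;
- $\rho^*$ contains no marked edge of $D$;
- neither $\rho$ nor $\rho^*$ contains a marked edge of a cell in $\mathcal C_j(D)$ with $j\geq1$.

Since $X$ is simply connected, there is a finite set of cells $\Phi$ with mod $2$ boundary $\rho+\gamma+\rho^*$. Select the side of $D$ used by $\rho$ if $D\notin\Phi$, and the other side if $D\in\Phi$. By parity, each marked edge on the selected side lies in $\gamma$ or in a cell of $\Phi\setminus\{D\}$.

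Likewise, if $E\in\Phi\cap\mathcal C_j(D)$ with $j\geq1$, then each marked edge of $E$ lies in $\gamma$ or in another cell of $\Phi$. Select a side of each such $E$ arbitrarily.

Now define a random sequence of cells starting with $E_0=D$. Given $E_j$, pick one of the two marked edges on its selected side uniformly. If this edge lies in $\gamma$, stop. Otherwise let $E_{j+1}$ be a cell of $\Phi\setminus\{E_j\}$ containing it, chosen by a fixed rule. The process stops, because $\Phi$ is finite and $|E_j|$ increases. A given cell is $E_j$ with probability at most $2^{-j}$, because parents are unique and the two marked edges lead to different children.

Let $y\in\gamma$ be an endpoint of the last edge picked, and let $x_D^\nu$ be the end of $D^+$ on the selected side. The first edge picked is reached from $x_D^\nu$ along at most $4k$ edges whose vertices are high on $D$. Together with (4.2), this gives
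$$|v(y)-v(x_D^\nu)|\leq36k\sum_j\mu(E_j).$$
By Jensen's inequality the right side has expectation at most $M(D)$. So some outcome gives the required vertex. ∎

Define the *jump* and the *error* of a cell by
$$J(D)=|v(x_D^1)-v(x_D^2)|,\qquad \mathcal E(D)=M(D)+\max_{x\in D^+}W(x).$$
Since the arcs $D^+$ are disjoint,
$$\|\mathcal E\|_p=O(k^2)\|dv\|_p. \tag{4.3}$$

**Lemma 4.6** (Counting jumps). For $h>0$, at most $\Lambda(v,h)$ cells satisfy $J(D)>\max(10\mathcal E(D),4h)$.

*Proof.* For such a cell, $v$ changes by less than $J(D)/10$ across each edge of $D^+$. So some vertex $x\in D^+$ has $|v(x)-v(x_D^\nu)|\geq0.4J(D)$ for both values of $\nu$. Attach to $D$ the ray from $x$ given by Lemma 4.4.

Take two such cells $D\neq D^*$, with $|D^*|\leq|D|$. By Lemma 4.5, on any path between their rays $v$ has diameter at least
$$0.4J(D)-W(x)-M(D)\geq0.3J(D)>h.$$
So no two of the rays are $h$-linked. ∎

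### 4.4 The Uniform Bound

Let $X,X'$ be the Cayley complexes of typical presentations with the same $m$ and $N$. They then have the same $k,p,\epsilon$ and $\tau$.

**Theorem 4.7** (Uniform gradient bound). Let $f:X'\to X$ be any quasi-isometry, and let $u$ be a function on $X$ given by Proposition 4.3. There is a function $v$ on $X'$ such that $|v|\leq1$, the difference $v-u\circ f$ tends to zero at infinity, and
$$\|dv\|_p=O(k^{-4}).$$
The implied constant does not depend on $f$.

*Proof.* Let $\mathcal V$ be the set of functions $v$ on $X'$ with $|v|\leq1$, with $\|dv\|_p<\infty$, and with $v-u\circ f\to0$. It contains $u\circ f$, since $f$ sends edges to paths of bounded length with bounded overlap. Fix a base vertex in $X'$, and let $v\in\mathcal V$.

Consider the cells with $J>10\mathcal E$. By Lemma 4.2, Proposition 4.3 and Lemma 4.6, at most $1/\epsilon$ of them have $J>480\epsilon$. For $j\geq 1$, at most $b^{k(j+1)}$ of them have $480\epsilon^{j+1}<J\leq480\epsilon^j$. Since $J\leq2$ everywhere, (4.3) gives
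$$\|J\|_p\leq10\|\mathcal E\|_p+2\epsilon^{-1/p}+480\sum_{j\geq1}k^{400(j+1)-801j}=O(k^2)\|dv\|_p+O(1). \tag{4.4}$$

Take random bridges with $s=\lfloor k/30\rfloor$, and put $v'(x)=\mathbb E\,v(y_x)$. Then $|v'|\leq1$, and $v'-v\to0$ at infinity because $dv\to0$. Following the bridge from $y_x$ to $y_{x'}$ shows that, for $e=xx'$,
$$|dv'(e)|\leq\mathbb E\,J(D_e)+\mathbb E\sum_{e'\in\gamma_e\setminus D_e^+}|dv(e')|.$$
The last sum has at most $32k$ terms.

We have $1/\tau=O(b^{-k/3})$ and $(b-1)^2\geq b$. So both sums in Lemma 3.7 are at most $b^{-k/100}=k^{-4p}$. The inequalities of Jensen and Hölder now give
$$\|dv'\|_p\leq k^{-4}\bigl(\|J\|_p+32k\|dv\|_p\bigr).$$
By (4.4), it follows that $v'\in\mathcal V$ and $\|dv'\|_p\leq\frac12\|dv\|_p+O(k^{-4})$. Starting from $u\circ f$ and iterating finitely many times proves the theorem. ∎

## 5 Rigidity

We first describe the shortest relations between cell classes in $H^2_c$. We then show that quasi-isometries preserve cell classes, and so preserve these relations.

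### 5.1 Edges are Minimal Cuts

By (T3), every edge satisfies $0.99\tau\leq|\delta e|\leq1.01\tau$.

**Proposition 5.1** (Small coboundaries). If $\alpha$ is a finite set of edges with $0<|\delta\alpha|\leq1.1\tau$, then $\delta\alpha=\delta e$ for some edge $e$. In particular, the classes $[C]\in H^2_c(X)$ are nonzero and pairwise distinct.

*Proof.* Choose $\alpha$ of least size with the given coboundary.

*Step 1: $\alpha$ is small.* Take random bridges, with $s$ the least integer such that $(b-1)^s\geq k^2$. Then $b^{2s}=O(k^8)$. Let $\psi(x)$ be the parity of $\alpha$ along the walk from $x$ to $y_x$. The $0$-cochain $\psi$ has finite support, and $\alpha'=\alpha+\delta\psi$ has the same coboundary as $\alpha$.

The value $\alpha'(e)$ is the parity of $\alpha$ on the arc of $D_e$ complementary to $\gamma_e$. So if $e\in\alpha'$, then either $D_e\in\delta\alpha$ or $\gamma_e$ contains an edge of $\alpha$. An edge lies in at most one arc $D^+$. Hence Lemma 3.7 gives
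$$|\alpha|\leq\mathbb E|\alpha'|\leq O(k^9/\tau)\,|\delta\alpha|+O(k^{-1}+k^9/\tau)\,|\alpha| .$$
As $\tau\geq k^{900}/m$, we conclude that $|\alpha|\leq k^{10}$.

*Step 2: one cluster.* Partition $\alpha$ into *clusters*, the classes of the equivalence relation generated by being at distance at most $k$. Let $\alpha_1$ be a cluster. By minimality, $\delta\alpha_1\neq\emptyset$. We claim that either $\delta\alpha_1=\delta e$ for some $e$, or $|\delta\alpha_1|\geq1.3\tau$.

The cluster lies in a ball $B$ of radius $k^{13}$, which is a tree. By convexity, a cell containing an edge of $B$ meets $B$ in a single path between two leaves. Colour the vertices of $B$ with two colours, changing colour exactly across $\alpha_1$. Such a cell belongs to $\delta\alpha_1$ precisely when its two leaves have different colours.

Each edge of $B$ divides the leaves into two *branches*. Call a branch *mixed* if it contains both colours. If some edge $e$ has no mixed branch, then $\delta\alpha_1=\delta e$. Otherwise we are in one of two cases.

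- *Some edge has two mixed branches.* Take a maximal path of such edges. At each of its two ends, the other $b$ branches pointing away from that end are monochromatic, and both colours occur among them. So each end has at least $b-1$ pairs of oppositely coloured branches.
- *Every edge has exactly one mixed branch.* Orient each edge towards that branch and take a sink, which cannot be a leaf. The $b+1$ branches pointing away from the sink are monochromatic, and any $b$ of them contain both colours. So each colour occurs at least twice, which gives at least $2(b-1)$ oppositely coloured pairs.

In either case we have $2(b-1)$ paths of length two, each joining two oppositely coloured branches. Every cell through one of these paths belongs to $\delta\alpha_1$, and no cell passes through two of them. By (T3),
$$|\delta\alpha_1|\geq2(b-1)\cdot0.99\,\tau/b\geq1.3\tau .$$
This proves the claim.

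*Step 3: conclusion.* Two edges at distance greater than $k$ lie in at most one common cell. So at most $k^{20}$ cells contain edges from two clusters. If there were two or more clusters, we would have $|\delta\alpha|\geq2(0.99\tau-k^{20})>1.1\tau$. Hence there is one cluster, and the claim finishes the proof. ∎

### 5.2 Quasi-isometries Preserve Cells

Let $X,X'$ be as in Section 4.4, and let $f:X'\to X$ be a quasi-isometry, extended to a cellular map.

**Proposition 5.2** (Cells go to cells). The isomorphism $f^*:H_c^2(X)\to H^2_c(X')$ restricts to a bijection between the classes of cells.

*Proof.* Fix a cell $C$ of $X$. Take $\omega$ and $u$ from Proposition 4.3, and $v$ from Theorem 4.7. Uniformly on $X'$, we have $|dv|=O(k^{-4})$ and $W,M=O(k^{-2})$. Since $|v|\to1$ at infinity, Lemma 4.4 gives $|v|=1-O(k^{-2})$ everywhere. Using the principal argument, define
$$\omega'(xx')=\frac1{2\pi}\arg\frac{v(x')}{v(x)},\qquad \psi(x)=\frac1{2\pi}\arg\frac{v(x)}{u(f(x))}.$$
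The cochain $\omega'-f^*\omega-\delta\psi$ is integer valued and tends to zero at infinity. So it has finite support. Therefore the integer cochain $\delta\omega'$ has finite support, and its reduction mod $2$ represents $f^*[C]$. Its value on a cell is the winding number of $v$ around that cell.

We claim that at most one cell has nonzero winding number. Suppose that $D\neq D^*$ both do, with $|D^*|\leq|D|$. Choose a point $\zeta$ of the unit circle at distance at least $1$ from both $v(x_D^1)$ and $v(x_{D^*}^1)$. Each of the two cells has a vertex where $v=\zeta+O(k^{-2})$. These vertices lie in $D^+$ and $(D^*)^+$, because $v$ varies by only $O(k^{-3})$ on the complementary arcs.

Take the rays from these vertices given by Lemma 4.4. Along both, $v=\zeta+O(k^{-2})$. By Proposition 4.3(1) and Lemma 4.2, the rays are $O(k^{-2})$-linked for $v$. But by Lemma 4.5, on every path between them $v$ has diameter at least $1-O(k^{-2})$. This contradiction proves the claim.

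Since $[C]\neq0$, it follows that $f^*[C]$ is the class of a single cell. The same argument applies to a quasi-inverse of $f$, which induces the inverse isomorphism. ∎

**Proposition 5.3** (From cells to an isomorphism). The map $f$ is at bounded distance from an isomorphism of complexes $F:X'\to X$. The bound depends only on the presentations and the constants of $f$.

*Proof.* By Propositions 5.1 and 5.2, $f$ determines a bijection of cells. It preserves the finite sets of cells whose classes sum to zero. By Proposition 5.1, it therefore matches the sets $\delta e$ in the two complexes.

Consider two distinct edges. If they are adjacent, they lie in between $0.99\tau/b$ and $1.01\tau/b$ common cells. If they are not adjacent, convexity shows that every common cell contains a fixed reduced path of length three. There are then at most $1.01\tau/b^2$ common cells.

So $\delta e$ determines $e$, and we obtain a bijection of edges that preserves adjacency in both directions. The maximal sets of pairwise adjacent edges are the stars of vertices. Hence the bijection comes from a graph isomorphism $F$, which induces the given bijection of cells.

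Let $\bar f$ be a quasi-inverse of $f$, and let $x$ be a vertex of a cell $C$ of $X$. The cochain $f^*1_C$ is supported in a ball about $\bar f(x)$, whose radius is bounded in terms of the presentations and the constants of $f$. Up to translation, there are finitely many pairs consisting of a vertex and a mod $2$ cochain supported in the ball of this radius about it. Each such cochain is cohomologous to at most one cell. So $F^{-1}(C)$, and with it $F^{-1}(x)$, is within a uniformly bounded distance of $\bar f(x)$. ∎

**Lemma 5.4** (Labels). Every automorphism of the complex $X$ is a left translation.

*Proof.* An automorphism preserves the number of cells through a path. By the first part of (T4), it sends each edge labelled $a$ to one labelled $a^{\pm1}$.

Extend a given edge labelled $a\in S$ to a path labelled $aac$, with $c\in S\setminus\{a\}$. The image is a reduced path, so its label is $aac^{\pm1}$ or $a^{-1}a^{-1}c^{\pm1}$. The second part of (T4) excludes the latter. Thus the automorphism preserves oriented labels, and is a translation. ∎

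### 5.3 The Main Results

*Proof of Theorem 1.5.* Let $F$ be given by Proposition 5.3. After composing with a translation, we may assume that $F(1)=1$. By Lemma 5.4, conjugation by $F$ is an isomorphism $\theta:G'\to G$, and $F=\theta$ on vertices. Since $F$ preserves adjacency, $\theta$ is induced by a relabelling. Since $F$ preserves cells, this relabelling carries $(R')^*$ to $R^*$.

If $R=R'$, then $F$ is a translation by Lemma 5.4. For uniqueness, a translation at bounded distance from the identity acts trivially on $H^2_c(X)$. It therefore fixes every cell, hence every edge and every vertex. ∎

*Proof of Theorems 1.1 and 1.2.* By Proposition 2.2, the presentation is typical with overwhelming probability. Theorem 1.5 then gives Theorem 1.1 and the first assertion of Theorem 1.2. For the variant in Remark 1.6, condition on the relator lengths, which are all at least $l/2$ with overwhelming probability.

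An equivalence class contains at most $2^mm!\,n!\,(2l)^n$ presentations, out of a total of at least $b^{nl}$. The ratio tends to zero, which gives the last assertion of Theorem 1.2. ∎

*Proof of Corollary 1.3.* A finitely generated group $\Gamma$ quasi-isometric to $G$ has a proper cobounded quasi-action on $G$. Theorem 1.1 gives a homomorphism $\Gamma\to\mathrm{QI}(G)=G$. By the uniform bound in Theorem 1.5, the resulting action by translations is at bounded distance from the quasi-action. It is therefore proper and cobounded, which proves (1).

An isomorphism $\varphi$ between finite index subgroups defines an element $g\in\mathrm{QI}(G)=G$. For $x$ in its domain, $\varphi(x)$ and $gxg^{-1}$ define the same element of $\mathrm{QI}(G)$. So they are equal, which proves (2). ∎

*Proof of Corollary 1.4.* There are $(1-o(1))b^{nl}$ typical presentations. By Theorem 1.5, each quasi-isometry class contains at most $2^mm!\,n!\,(2l)^n$ of them. This is the lower bound. The upper bound holds because the stated expression is the asymptotic number of isomorphism classes [Kap26]. ∎
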